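\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\tr}[1]{\mathrm{Tr}\left[#1\right]}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ub}{\mathrm{ub}}
\newcommand{\ch}{\mathrm{ch}}

\title{A Negative Solution to the Finite-Dimensional\\
Complemented Subspace Problem in $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $1<p<\infty$, $p\ne2$, we construct $n$-dimensional subspaces of $\ell_p^M$
that are complemented with a constant depending only on $p$, and in which every
basis has unconditional constant at least a fixed power of $n$. The exponent is
optimal up to a universal factor. The subspaces contain $n-o(n)$ coordinate
vectors. Thus restricted invertibility, which gives coordinates on a large part
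of such a space, cannot be extended to give coordinates on all of it. The
obstruction is a Chern number, and the proof works over both the real and the
complex field.
\end{abstract}

\section{Introduction}

Bourgain and Tzafriri developed restricted invertibility in order to understand
the finite-dimensional complemented subspaces of $L_p$. Call a subspace
\emph{$\lambda$-complemented} if it is the range of a projection of norm at most
$\lambda$, and write
\[
  \theta=\left|\tfrac12-\tfrac1p\right|.
\]
Every $n$-dimensional subspace of $L_p$ is within Banach--Mazur distance
$n^\theta$ of $\ell_2^n$ \cite{lewis}. Their application concerns the subspaces
for which this is nearly sharp.

\begin{theorem}[Bourgain--Tzafriri \cite{bt87}]\label{thm:bt}
Let $1<p<\infty$ and let $X$ be an $n$-dimensional $\lambda$-complemented
subspace of $L_p$ with $d(X,\ell_2^n)\ge\delta n^\theta$. Then $X$ has a
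$C$-complemented subspace that is $C$-isomorphic to $\ell_p^k$ for some
$k\ge n/C$, where $C$ depends only on $p$, $\lambda$ and $\delta$.
\end{theorem}

The Euclidean selection principle from the same paper is now well understood.
Spielman and Srivastava \cite{ss} gave it a short constructive proof, Naor and
Youssef \cite{ny} refined it, and Marcus, Spielman and Srivastava \cite{mss}
proved its partition form, the Kadison--Singer conjecture. The structural
question behind Theorem~\ref{thm:bt} has remained open: does the \emph{whole} of
a well-complemented subspace have good coordinates?

To make this precise, let $\ub(X)$ be the least $D$ for which $X$ has a basis
$\{x_i\}$ with
\[
  \Big\|\sum_i\pm a_ix_i\Big\|\le D\Big\|\sum_i a_ix_i\Big\|
\]
for all scalars $a_i$ and all choices of signs. The finite-dimensional
complemented subspace problem asks whether $\ub(X)$ is bounded by a function of
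$p$ and $\lambda$ for all finite-dimensional $\lambda$-complemented subspaces $X$
of $L_p$. See \cite{js} for a survey of this area.

The classical constructions of complemented subspaces, due to Rosenthal
\cite{rosenthal}, Schechtman \cite{schechtman}, and Bourgain, Rosenthal and
Schechtman \cite{brs}, all come with unconditional bases. Arbitrary subspaces of
$L_p$ can have large unconditional constants \cite{gl,fkp}. However, those
proofs bound the constant of local unconditional structure, which is at most
$\lambda$ for a $\lambda$-complemented subspace. Passing to an
infinite-dimensional sum does not help either, because the $\ell_p$-sum of any
sequence of uniformly complemented finite-dimensional subspaces is isomorphic to
$\ell_p$ \cite{pel}. We know of no earlier lower bound that tends to infinity
for fixed $p$ and $\lambda$.

We show that the answer is negative, by a polynomial margin.

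\begin{theorem}\label{mainthm}
Let $1<p<\infty$, $p\ne2$, and let the scalars be real or complex. There is a
constant $C_p$ such that for every $n$ there are an integer $M$ and an
$n$-dimensional subspace $X\subset\ell_p^M$ with the following properties.
\begin{enumerate}
\item $X$ is $C_p$-complemented in $\ell_p^M$.
\item $X$ contains at least $n-C_p\,n^{1-\theta/2}$ of the coordinate unit
      vectors.
\item $\ub(X)\ge n^{\theta/5000}/C_p$.
\end{enumerate}
\end{theorem}

Since $\ub(X)\le d(X,\ell_2^n)\le n^\theta$ for every $n$-dimensional subspace
of $L_p$, the exponent has the right dependence on $p$. We have not tried to
optimize the number $5000$. By the second property, $X$ satisfies the hypothesis
of Theorem~\ref{thm:bt}, and it satisfies the conclusion with $k=n-o(n)$. Even
so, $X$ is polynomially far from every space with a $1$-unconditional basis.

We do not settle the endpoints $p=1$ and $p=\infty$. There the question is
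equivalent to the finite-dimensional $P_\lambda$ problem, which has a positive
answer for $\lambda$ close to $1$ \cite{zippin,linear} and is open in general.

Our construction starts from a four-dimensional torus of iterated Rosenthal
spaces. Neighboring spaces on the torus are uniformly isomorphic, while distant
ones are far apart in the weak distance of Tomczak-Jaegermann \cite{tj}. As a
result, \emph{every} bounded operator on their direct sum looks local when it is
tested by traces. We then apply a projection with nonzero Chern number. The
principle that a Chern number obstructs a basis of localized vectors comes from
the theory of Wannier functions \cite{thouless,mppt}. The trace formula that we
use for this number is of the kind found in \cite{cm,kitaev}, and the projection
is the lattice Dirac model of \cite{qhz}. Index obstructions were used by Gowers
and Maurey \cite{gm} to distinguish infinite-dimensional Banach spaces. What is
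new here is that the norm of $L_p$ itself forces the locality, in finite
dimensions and at an exponential rate.

\section{Proof of the Theorem}

Until the last paragraph we assume $p>2$. The scalar field is $\K$, the
Euclidean norm is $|\cdot|$, and $C$ denotes constants that depend only on $p$
and may change from line to line.

Call a family of operators $\{A_t\}_{t\in\mathcal T}$ on a finite-dimensional
space, indexed by a finite set $\mathcal T$, a \emph{partition of the identity}
if $\sum_tA_t=I$. Given an alternating function $V:\mathcal T^5\to\R$, we will
study the quantity
\[
  \ch(A)=\sum_{t_0,\dots,t_4}V(t_0,\dots,t_4)\,\tr{A_{t_0}\cdots A_{t_4}}.
\]
Our space will carry a partition for which this quantity is large. An
unconditional basis supplies a second partition whose members commute. The first
lemma compares the two through the coboundary
\[
  \delta V(t_0,\dots,t_5)=\sum_{j=0}^5(-1)^jV(t_0,\dots,\widehat{t_j},\dots,t_5).
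\]

\begin{lemma}\label{lem:words}
Let $\{A_t\}$ and $\{B_t\}$ be partitions of the identity, and suppose that the
$B_t$ commute with one another. For a word $W=W^0\cdots W^5$ in the letters $A$
and $B$, put
\[
  \Delta(W)=\sum_{t_0,\dots,t_5}\delta V(t_0,\dots,t_5)\,
  \tr{W^0_{t_0}\cdots W^5_{t_5}}.
\]
Then
\begin{equation}\label{eqn:words}
  \ch(A)=-\Delta(AAAAAB)-\tfrac12\Delta(AAABAB)-\tfrac16\Delta(ABABAB).
\end{equation}
\end{lemma}

\begin{proof}
For a word $W$ of length five, let
\[
  \mu(W)=\sum_{t_0,\dots,t_4}V(t_0,\dots,t_4)\,\tr{W^0_{t_0}\cdots W^4_{t_4}},
\]
so that $\ch(A)=\mu(AAAAA)$. A cycle of length five is an even permutation, so
$\mu$ is invariant under rotations of the word. If two cyclically adjacent
letters are both $B$, then exchanging their indices preserves the trace and
changes the sign of $V$. In that case $\mu(W)=0$.

Now let $W$ have length six. The $j$th term of $\delta V$ does not depend on
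$t_j$, and summing over $t_j$ replaces $W^j_{t_j}$ by the identity. Hence
$\Delta(W)$ is the alternating sum of $\mu$ over the six words obtained by
deleting one letter. This gives
\begin{align*}
  \Delta(AAAAAB)&=\mu(AAAAB)-\mu(AAAAA),\\
  \Delta(AAABAB)&=\mu(AABAB)-2\mu(AAAAB),\\
  \Delta(ABABAB)&=-3\mu(AABAB),
\end{align*}
and \eqref{eqn:words} follows.
\end{proof}

We will choose $V$ so that $\delta V$ vanishes on tuples of nearby points. To
bound the right-hand side of \eqref{eqn:words}, we then need spaces for which
the remaining traces are small, whichever basis produced the $B_t$.

Fix an integer $k\ge2$ and let $m=k^8$. For $0\le j\le8$, a \emph{$j$-block} is
a subset of $[k]^8$ obtained by fixing the first $8-j$ coordinates. It has $k^j$
elements. For $x\in\K^{[k]^8}$ let
\[
  \nu_j(x)=\Big(\sum_{j\text{-blocks }\beta}|x_\beta|^p\Big)^{1/p},
\]
where $x_\beta$ is the restriction of $x$ to $\beta$. Thus $\nu_0$ is the
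$\ell_p$ norm, $\nu_8$ is the Euclidean norm, and $\nu_j(x)\le|x|$ for all $j$.
Call $w=(w_0,\dots,w_8)$ \emph{admissible} if
\[
  k^{\theta/2}\ge w_0\ge w_1\ge\dots\ge w_8=1.
\]
For admissible $w$, let $E_w$ be $\K^{[k]^8}$ with the norm
\[
  \|x\|_w=\max_{0\le j\le8}w_j\nu_j(x).
\]
Note that $|x|\le\|x\|_w\le w_0|x|$.

These spaces are obtained by iterating Rosenthal's construction, and the next
lemma is essentially his. Its proof uses his inequality \cite{rosenthal}: for
independent mean-zero random variables $g_h$ and $p>2$,
\begin{equation}\label{eqn:rosenthal}
  \Big\|\sum_hg_h\Big\|_p\approx
  \max\Big\{\Big(\sum_h\|g_h\|_p^p\Big)^{1/p},\ \Big\|\sum_hg_h\Big\|_2\Big\},
\end{equation}
where $\approx$ denotes equality up to factors depending only on $p$.

\begin{lemma}\label{lem:rosenthal}
Every $E_w$ is $C$-isomorphic to a $C$-complemented subspace of some $\ell_p^M$.
\end{lemma}

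\begin{proof}
Define $\nu_i$ on $\K^{[k]^j}$, for $i\le j$, in the same way as above. We
construct by induction on $j$ a finite probability space $\Omega_j$ and a linear
map $J_j$ from $\K^{[k]^j}$ to the mean-zero functions on $\Omega_j$, such that
\begin{equation}\label{eqn:induct}
  \|J_jx\|_2=\frac{w_j}{w_0}|x|,\qquad
  \|J_jx\|_p\approx\max_{i\le j}\frac{w_i}{w_0}\nu_i(x),
\end{equation}
and such that the orthogonal projection $\Pi_j$ onto the range of $J_j$ has norm
at most $C$ on $L_p$. There are only eight steps, so the constants may grow at
each one. The map $w_0J_8$ will be the required embedding.

For $j=0$, send $1$ to a random sign. For $j\ge1$, enlarge $\Omega_{j-1}$ by an
independent event $H$ of probability $\pi_j=(w_j/w_{j-1})^{1/\theta}$, and put
\[
  J'x=\pi_j^{-1/p}\,1_H\,J_{j-1}x.
\]
This preserves $L_p$ norms and multiplies $L_2$ norms by
$\pi_j^\theta=w_j/w_{j-1}$. The orthogonal projection $\Pi'$ onto the range of
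$J'$ restricts a function to $H$ and applies $\Pi_{j-1}$ there, so it has the
same $L_p$ bound as $\Pi_{j-1}$.

Let $\Omega_j$ be the product of $k$ copies of the enlarged space. Split
$x\in\K^{[k]^j}$ as $(x_1,\dots,x_k)$ according to the first coordinate, and set
\[
  (J_jx)(\omega)=\sum_{h=1}^k(J'x_h)(\omega_h).
\]
Since $\nu_i(x)^p=\sum_h\nu_i(x_h)^p$ for $i<j$, \eqref{eqn:induct} follows from
\eqref{eqn:rosenthal}.

Finally, $\Pi_jf=\sum_h(\Pi'f_h)(\omega_h)$, where $f_h=\E[f\mid\omega_h]-\E f$.
The map $f\mapsto(f_h)_h$ has norm at most $1$ from $L_2$ to $\ell_2(L_2)$ and at
most $2$ from $L_\infty$ to $\ell_\infty(L_\infty)$. By interpolation,
$(\sum_h\|f_h\|_p^p)^{1/p}\le2\|f\|_p$. We also have
$\|\Pi_jf\|_2\le\|f\|_2\le\|f\|_p$. So \eqref{eqn:rosenthal} gives
$\|\Pi_jf\|_p\le C\|f\|_p$.
\end{proof}

For admissible $w$ and $w'$, let
\[
  \rho(w,w')=\max_j\big|\log(w_j/w_j')\big|.
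\]
The formal identity from $E_w$ to $E_{w'}$ has norm at most $e^{\rho(w,w')}$.
The next lemma is a strong converse: each of the eight parameters is detected by
traces of arbitrary operators.

\begin{lemma}\label{lem:trace}
Let $w$ and $w'$ be admissible.
\begin{enumerate}
\item[(a)] For all operators $T:E_w\to E_{w'}$ and $S:E_{w'}\to E_w$,
\[
  |\tr{ST}|\le Cm\,e^{-\rho(w,w')}\|S\|\|T\|.
\]
\item[(b)] If $N\le m^{1+\theta}$, then for all $T:E_w\to\ell_p^N$ and
$S:\ell_p^N\to E_w$,
\[
  |\tr{ST}|\le Cm\,k^{-\theta}\|S\|\|T\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\|S\|,\|T\|\le1$. Write $\langle x,y\rangle=\sum_ix_iy_i$.

(a) We first bound $T$ in two Euclidean senses. Clearly $|Tx|\le w_0|x|$. Next,
a vector $\epsilon$ of independent random signs on $[k]^8$ has
$\nu_i(\epsilon)=\sqrt m\,k^{-\theta(8-i)}$, so $\|\epsilon\|_w=\sqrt m$.
Therefore the Frobenius norm of $T$ satisfies
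\begin{equation}\label{eqn:frob}
  \|T\|_F^2=\E|T\epsilon|^2\le\E\|T\epsilon\|_{w'}^2\le m.
\end{equation}

Fix $j$. Choose a $j$-block $\beta$ uniformly at random, and let $\xi$ have
independent random signs on $\beta$ and zeros elsewhere. For every $y$,
\[
  |\langle y,\xi\rangle|\le k^{j/2}|y_\beta|\le k^{j/2}\|y\|_w/w_j.
\]
Taking $y=ST\xi$, we get
\begin{equation}\label{eqn:test}
  |\tr{ST}|=\frac m{k^j}\,\big|\E\langle ST\xi,\xi\rangle\big|
  \le\frac{m}{k^{j/2}w_j}\sum_{i=0}^8w_i'\,\E\,\nu_i(T\xi).
\end{equation}
We claim that each of the nine summands is at most $Cw_j'k^{j/2}$.

If $i\ge j$, then $w_i'\nu_i(T\xi)\le w_j'|T\xi|$, and \eqref{eqn:frob} gives
$\E|T\xi|^2=k^j\|T\|_F^2/m\le k^j$.

If $i<j$, condition on $\beta$. For an $i$-block $\beta'$, let $h_{\beta'}$ be
the Frobenius norm of the submatrix of $T$ with rows $\beta'$ and columns
$\beta$. Since the Euclidean operator norm of $T$ is at most $w_0$,
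\[
  h_{\beta'}\le w_0k^{i/2}\qquad\text{and}\qquad
  \sum_{\beta'}h_{\beta'}^2\le w_0^2k^j.
\]
By the Kahane--Khintchine inequality, $\E|(T\xi)_{\beta'}|^p\le Ch_{\beta'}^p$.
Hence
\[
  \E\,\nu_i(T\xi)\le C\Big(\sum_{\beta'}h_{\beta'}^p\Big)^{1/p}
  \le Cw_0\,k^{i\theta}k^{j/p}=Cw_0\,k^{j/2}k^{-\theta(j-i)}.
\]
As $w_i'w_0\le k^\theta$ and $w_j'\ge1$, the claim holds in this case too.

Thus \eqref{eqn:test} gives $|\tr{ST}|\le Cm\,w_j'/w_j$. Exchanging the roles of
the two spaces gives the same bound with $w_j/w_j'$. Since $j$ was arbitrary,
this proves (a).

(b) Every row of $T$ has Euclidean norm at most $w_0$. With $\epsilon$ as above,
Khintchine's inequality gives
\[
  |\tr{ST}|=\big|\E\langle ST\epsilon,\epsilon\rangle\big|
  \le\sqrt m\;\E\|T\epsilon\|_p\le C\sqrt m\,N^{1/p}w_0.
\]
Here $N^{1/p}\le m^{1/2-\theta+\theta/p}\le\sqrt m\,k^{-4\theta}$ and
$w_0\le k^{\theta/2}$, which proves (b).
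\end{proof}

The last ingredient is the projection. We work in four dimensions because the
first Chern number of a projection on a two-dimensional torus cancels when
complex matrices are replaced by real ones. The second Chern number survives.

\begin{lemma}\label{lem:kernel}
There are $\alpha>0$ and real $8\times8$ matrices $K(s)$, $s\in\Z^4$, with
$\|K(s)\|=O(e^{-\alpha\|s\|_\infty})$, such that $K*K=K$ and
\[
  \gamma:=\sum_{s_0+\dots+s_4=0}\det(s_0,s_1,s_2,s_3)\,
  \tr{K(s_0)\cdots K(s_4)}\ne0.
\]
\end{lemma}

\begin{proof}
Let $\Gamma_1,\dots,\Gamma_5$ be the Dirac matrices. These are anticommuting
Hermitian $4\times4$ matrices with $\Gamma_i^2=I$ and
$\Gamma_1\cdots\Gamma_5=\pm I$. A product of between one and four distinct
$\Gamma_i$ has trace zero. For $x\in(\R/2\pi\Z)^4$, let
\[
  v(x)=(\sin x_1,\dots,\sin x_4,\ \cos x_1+\dots+\cos x_4-3).
\]
If all the sines vanish, the last coordinate is an odd integer. So $v$ never
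vanishes, and $u=v/|v|$ is a real-analytic map from the torus to $S^4$. The only
preimage of $(0,0,0,0,1)$ is $x=0$, and it is a regular point. Hence $u$ has
degree $\pm1$.

The matrix $F(x)=\frac12(I+\sum_iu_i(x)\Gamma_i)$ is idempotent and
real-analytic in $x$. Its Fourier coefficients $K_0(s)$ therefore decay
exponentially and satisfy $K_0*K_0=K_0$. Let $\gamma_0$ be the sum in the
statement with $K_0$ in place of $K$. Expanding in Fourier series,
\[
  \gamma_0=(2\pi)^{-4}\int\tr{(dF)^{\wedge4}F}.
\]
Only products of all five $\Gamma_i$ contribute to this trace, so
\[
  \tr{(dF)^{\wedge4}F}=\pm\frac{4\cdot4!}{32}\;u^*(\mathrm{vol}_{S^4}).
\]
It follows that $\gamma_0$ is real and nonzero.

Let $K(s)$ be the matrix of $K_0(s)$ acting on $\mathbb C^4=\R^8$. This operation
preserves sums and products, and it replaces a trace by twice its real part. So
$K*K=K$ and $\gamma=2\gamma_0$.
\end{proof}

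\begin{proof}[Proof of Theorem \ref{mainthm}]
For bounded $n$ we can take $X=\ell_p^n$ and adjust $C_p$, so assume that $n$ is
large in terms of $p$. With $\alpha$ from Lemma~\ref{lem:kernel}, set
\[
  \kappa=\frac{\alpha}{4\pi},\qquad
  k=\Big\lceil n^{\frac1{8(1+\theta)}}\Big\rceil,\qquad m=k^8,\qquad
  r=\Big\lfloor\frac{\theta\log k}{32\kappa}\Big\rfloor.
\]

\medskip\noindent\emph{The space.}
Let $G=(\Z/r\Z)^4$, with the metric $d$ induced by the $\ell_\infty$ norm. For
$t\in G$, let $\phi_0(t),\dots,\phi_7(t)$ list the cosines and sines of the four
angles $2\pi t_i/r$. Define
\[
  w_j(t)=\exp\big(\kappa r\,(15-2j+\phi_j(t))\big)\quad(0\le j\le7),
  \qquad w_8(t)=1.
\]
These weights are nonincreasing in $j$, and
$w_0(t)\le e^{16\kappa r}\le k^{\theta/2}$. So $w(t)$ is admissible. Comparing
chords with arcs gives
\begin{equation}\label{eqn:bilip}
  2\kappa\,d(t,t')\le\rho\big(w(t),w(t')\big)\le2\pi\kappa\,d(t,t').
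\end{equation}

Let $Z_0$ be the $\ell_p$-sum of eight copies of $E_{w(t)}$ for each $t\in G$.
An element of $Z_0$ assigns to each $t$ an $8$-tuple $x(t)$ of vectors in
$\K^{[k]^8}$. Define
\[
  (P_0x)(t)=\sum_{s\in\Z^4}K(s)\,x(t-s),
\]
where $K(s)$ acts on the eight components. Since $K*K=K$, this is a projection.
By the upper bound in \eqref{eqn:bilip}, the term indexed by $s$ has norm at most
\[
  Ce^{-\alpha\|s\|_\infty}e^{2\pi\kappa\|s\|_\infty}
  =Ce^{-\alpha\|s\|_\infty/2}.
\]
Hence $\|P_0\|\le C$.

Let $Y$ be the range of $P_0$. We have $\dim Y\le8mr^4\le n^{1-\theta/2}$,
because $m\le2^8n^{1-2\theta/3}$ and $r\le C\log n$. Put $N=n-\dim Y$, so that
$0\le N\le m^{1+\theta}$, and let
\[
  Z=Z_0\oplus_p\ell_p^N,\qquad P=P_0\oplus I,\qquad X=P(Z)=Y\oplus_p\ell_p^N.
\]
By Lemma~\ref{lem:rosenthal}, $Z_0$ is $C$-isomorphic to a $C$-complemented
subspace of a finite-dimensional $\ell_p$ space. So $X$ is $C$-isomorphic to a
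subspace with the first two properties in the theorem. It remains to bound
$\ub(X)$ from below.

\medskip\noindent\emph{Locality.}
Let $\mathcal T=G\cup\{*\}$, with $d(t,*)=r$ for $t\in G$. Let $Q_t$ be the
coordinate projection of $Z$ onto the eight summands at $t\in G$, and let $Q_*$
be the projection onto $\ell_p^N$. For distinct $t,t'\in\mathcal T$ and all
operators $S,T$ on $Z$,
\begin{equation}\label{eqn:local}
  |\tr{Q_tSQ_{t'}T}|\le Cm\,e^{-2\kappa d(t,t')}\|S\|\|T\|.
\end{equation}
Indeed, the trace is a sum of at most $64$ traces of the kind treated in
Lemma~\ref{lem:trace}. If $t,t'\in G$, apply part (a) and the lower bound in
\eqref{eqn:bilip}. Otherwise apply part (b) and $k^{-\theta}\le e^{-32\kappa r}$.

\medskip\noindent\emph{The Chern number.}
A subset of $G$ of diameter less than $r/4$ has an isometric lift to $\Z^4$,
which is unique up to translation. If $t_0,\dots,t_4$ form such a set, with lifts
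$\tilde t_i$, define
\[
  V(t_0,\dots,t_4)=\det(\tilde t_1-\tilde t_0,\dots,\tilde t_4-\tilde t_0).
\]
Set $V=0$ on all other tuples in $\mathcal T^5$. The displayed number is also
the determinant of the $5\times5$ matrix with rows $(1,\tilde t_i)$, so $V$ is
alternating. Moreover $|V|\le r^4$.

The coboundary $\delta V$ vanishes on every $6$-tuple of diameter less than
$r/4$. If the tuple lies in $G$, then $\delta V$ is the expansion of the
determinant with rows $(1,1,\tilde t_i)$, which has two equal columns. Otherwise
every entry of the tuple is $*$.

The operators $A_t=PQ_t|_X$ form a partition of the identity of $X$. For
$t,t'\in G$, the block $Q_tPQ_{t'}$ is the sum of $K(s)\otimes I_m$ over all
$s\equiv t-t'\pmod r$. By translation invariance,
\[
  \frac{\ch(A)}{mr^4}=\sum_{s_0+\dots+s_4\equiv0\ (\mathrm{mod}\ r)}
  V(0,-s_0,\dots,-s_0-s_1-s_2-s_3)\,\tr{K(s_0)\cdots K(s_4)}.
\]
Fix $s_0,\dots,s_4$ and let $r\to\infty$. The corresponding term is eventually
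absent unless $s_0+\dots+s_4=0$. In that case its coefficient is eventually
$\det(s_0,s_1,s_2,s_3)$. For every $r$ the coefficient is bounded by
$4!\,(\sum_i\|s_i\|_\infty)^4$, and $K$ decays exponentially. By dominated
convergence the sum tends to $\gamma$. So for large $n$,
\begin{equation}\label{eqn:large}
  |\ch(A)|\ge\tfrac12|\gamma|\,mr^4.
\end{equation}

\medskip\noindent\emph{The unconditional constant.}
Take any basis of $X$, and let $D$ be its unconditional constant. For a choice
of signs $\eta$, let $U_\eta$ multiply the basis vectors by those signs, so that
$\|U_\eta\|\le D$. Averaging over uniformly random signs, define
\[
  B_t=\E\,U_\eta A_tU_\eta.
\]
This is the diagonal part of $A_t$ in the given basis. Hence the $B_t$ commute
and form a partition of the identity.

Let $W$ be one of the three words in \eqref{eqn:words}, and consider a tuple on
which $\delta V\ne0$. Two of its entries satisfy $d(t_i,t_j)\ge r/4$. The word
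contains at most three letters $B$. Replace each of them by its defining average,
and extend operators from $X$ to $Z$ by composing with $P$. This expresses
$\tr{W^0_{t_0}\cdots W^5_{t_5}}$ as an average of traces $\tr{Q_{t_i}SQ_{t_j}T}$
with $\|S\|\|T\|\le CD^6$. By \eqref{eqn:local},
\[
  \big|\tr{W^0_{t_0}\cdots W^5_{t_5}}\big|\le CmD^6e^{-\kappa r/2}.
\]
There are $(r^4+1)^6$ tuples, and $|\delta V|\le6r^4$. So Lemma~\ref{lem:words}
gives
\[
  |\ch(A)|\le Cm\,r^{28}D^6e^{-\kappa r/2}.
\]
Comparing this with \eqref{eqn:large}, we find that $D\ge e^{\kappa r/13}$ for
large $n$. Finally, $e^{\kappa r}\ge e^{-\kappa}k^{\theta/32}$ and
$k\ge n^{1/12}$, so
\[
  \ub(X)\ge n^{\theta/4992}/C.
\]
This proves the theorem for $p>2$.

For $1<p<2$, apply the construction to the conjugate exponent, which has the
same $\theta$, and take the range of the adjoint of the resulting projection.
The adjoint has the same norm and is the identity on the same summand of $N$
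coordinates. Its range is $C$-isomorphic to $X^*$, and $\ub(X^*)=\ub(X)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{brs} J.~Bourgain, H.~P. Rosenthal and G.~Schechtman.
An ordinal $L^p$-index for Banach spaces, with application to complemented
subspaces of $L^p$. \emph{Ann. of Math.} 114 (1981), 193--228.

\bibitem{bt87} J.~Bourgain and L.~Tzafriri.
Invertibility of ``large'' submatrices with applications to the geometry of
Banach spaces and harmonic analysis. \emph{Israel J. Math.} 57 (1987), 137--224.

\bibitem{cm} A.~Connes and H.~Moscovici.
Cyclic cohomology, the Novikov conjecture and hyperbolic groups.
\emph{Topology} 29 (1990), 345--388.

\bibitem{fkp} T.~Figiel, S.~Kwapie\'n and A.~Pe{\l}czy\'nski.
Sharp estimates for the constants of local unconditional structure of Minkowski
spaces. \emph{Bull. Acad. Polon. Sci.} 25 (1977), 1221--1226.

\bibitem{gl} Y.~Gordon and D.~R. Lewis.
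Absolutely summing operators and local unconditional structures.
\emph{Acta Math.} 133 (1974), 27--48.

\bibitem{gm} W.~T. Gowers and B.~Maurey.
Banach spaces with small spaces of operators.
\emph{Math. Ann.} 307 (1997), 543--568.

\bibitem{js} W.~B. Johnson and G.~Schechtman.
Finite dimensional subspaces of $L_p$. In \emph{Handbook of the Geometry of
Banach Spaces}, Vol.~I, North-Holland, 2001, 837--870.

\bibitem{kitaev} A.~Kitaev.
Anyons in an exactly solved model and beyond.
\emph{Ann. Physics} 321 (2006), 2--111.

\bibitem{lewis} D.~R. Lewis.
Finite dimensional subspaces of $L_p$. \emph{Studia Math.} 63 (1978), 207--212.

\bibitem{linear}
Linear stability in the finite-dimensional $P_\lambda$ problem near $\lambda=1$.
Preprint, arXiv:2612.13590, 2026.

\bibitem{mss} A.~W. Marcus, D.~A. Spielman and N.~Srivastava.
Interlacing families II: Mixed characteristic polynomials and the
Kadison--Singer problem. \emph{Ann. of Math.} 182 (2015), 327--350.

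\bibitem{mppt} D.~Monaco, G.~Panati, A.~Pisante and S.~Teufel.
Optimal decay of Wannier functions in Chern and quantum Hall insulators.
\emph{Comm. Math. Phys.} 359 (2018), 61--100.

\bibitem{ny} A.~Naor and P.~Youssef.
Restricted invertibility revisited. In \emph{A Journey Through Discrete
Mathematics}, Springer, 2017, 657--691.

\bibitem{pel} A.~Pe{\l}czy\'nski.
Projections in certain Banach spaces. \emph{Studia Math.} 19 (1960), 209--228.

\bibitem{qhz} X.-L. Qi, T.~L. Hughes and S.-C. Zhang.
Topological field theory of time-reversal invariant insulators.
\emph{Phys. Rev. B} 78 (2008), 195424.

\bibitem{rosenthal} H.~P. Rosenthal.
On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random
variables. \emph{Israel J. Math.} 8 (1970), 273--303.

\bibitem{schechtman} G.~Schechtman.
Examples of $\mathcal L_p$ spaces $(1<p\ne2<\infty)$.
\emph{Israel J. Math.} 22 (1975), 138--147.

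\bibitem{ss} D.~A. Spielman and N.~Srivastava.
An elementary proof of the restricted invertibility theorem.
\emph{Israel J. Math.} 190 (2012), 83--91.

\bibitem{thouless} D.~J. Thouless.
Wannier functions for magnetic sub-bands.
\emph{J. Phys. C} 17 (1984), L325--L327.

\bibitem{tj} N.~Tomczak-Jaegermann.
The weak distance between finite-dimensional Banach spaces.
\emph{Math. Nachr.} 119 (1984), 291--307.

\bibitem{zippin} M.~Zippin.
The range of a projection of small norm in $\ell_1^n$.
\emph{Israel J. Math.} 39 (1981), 349--358.

\end{thebibliography}

\end{document}
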